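\documentclass[reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem*{theoremA}{Theorem~A}
\newtheorem*{theoremB}{Theorem~B}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand*{\ZZ}{\mathbb{Z}}
\newcommand*{\QQ}{\mathbb{Q}}
\newcommand*{\FF}{\mathbb{F}}
\renewcommand*{\AA}{\mathbb{A}}
\newcommand*{\PP}{\mathbb{P}}
\newcommand*{\Gm}{\mathbb{G}_m}
\newcommand*{\Oo}{\mathcal{O}}
\newcommand*{\Ff}{\mathcal{F}}
\newcommand*{\mm}{\mathfrak{m}}
\newcommand*{\K}{\mathrm{K}}
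\renewcommand*{\H}{\mathrm{H}}
\newcommand*{\sEnd}{\mathcal{E}nd}
\newcommand*{\sHom}{\mathcal{H}om}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\at}{at}

\begin{document}

\title{Stably free modules over Fermat cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the Hermite ring conjecture in every positive characteristic. For each prime $p$ and each $r\geq p$, we write down a normal local domain $R$ of characteristic $p$ and dimension $r$, and a stably free $R[t]$-module of rank $r$ that is not free. The dimension is minimal for the rank, and by a theorem of Rao the condition $r\geq p$ is necessary. The same method gives non-free stably free modules of rank $d-2$ on smooth affine $d$-folds for all $d\geq 4$, over any field.
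\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A commutative ring is called \emph{Hermite} if all its finitely generated stably free modules are free. Local rings are Hermite, and by the theorem of Quillen and Suslin so are polynomial rings over fields. The \emph{Hermite ring conjecture}, formulated by Lam in 1978, asserts that $R[t]$ is Hermite whenever $R$ is; see \cite[Chapter~V, \S\,3]{Lam}. Quillen's patching theorem \cite{Qu} reduces it to local rings $R$. It holds for local rings of smooth varieties by a theorem of Lindel \cite{Li}, and for all rings of dimension at most one \cite{Ye}. Further cases were obtained by Roitman \cite{Ro} and Rao \cite{Ra88,Ra91} under assumptions on the residue characteristic.

In this paper, we show that the conjecture is false, and we determine the characteristics in which it fails in the largest possible rank. If $R$ is a noetherian local ring of dimension $r$, then stably free $R[t]$-modules of rank greater than $r$ are free \cite{Pl}. Those of rank $r$ are therefore kernels of unimodular rows of length $r+1$. Such a kernel is free if and only if the row can be completed to an invertible matrix. The following result is proved in \cite{Ra88}.

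\begin{theorem*}[Rao]
Let $R$ be a noetherian local ring of dimension $r$ in which $r!$ is invertible. Then every unimodular row of length $r+1$ over $R[t]$ is completable.
\end{theorem*}

The assumption on $r!$ cannot be removed for any $r\geq 2$ and any prime $p\leq r$:

\begin{theoremA}
Let $p$ be a prime, let $r\geq p$, and let $m\geq r+2$ be prime to $p$. Let $K=k_0(a_0,\dots,a_r)$ be a rational function field over a field $k_0$ of characteristic $p$, and let $R$ be the local ring at the origin of
\[
K[x_0,\dots,x_r]/(x_0^m+\dots+x_r^m).
\]
Then the row
\[
(a_0-tx_0,\;a_1-tx_1,\;\dots,\;a_r-tx_r)
\]
over $R[t]$ is unimodular but not completable. In particular, $R$ is Hermite and $R[t]$ is not.
\end{theoremA}

Here, $R$ is a normal domain of dimension $r$. The smallest case is the surface singularity $x_0^5+x_1^5+x_2^5=0$ in characteristic two. There are also counterexamples with any prescribed residue field of positive characteristic, and counterexamples that are domains of characteristic zero (Corollary~\ref{cor:variants}). We know of no earlier counterexample. Our method says nothing about rows of length $r+1$ over rings in which $r!$ is invertible. Suslin's question about such rows, for which see \cite{Ra88}, is not answered here, and neither is the conjecture for $\QQ$-algebras.

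\medskip

The method also applies to smooth affine varieties of dimension $d$ over an algebraically closed field. On such varieties, stably free modules of rank at least $d$ are free by theorems of Bass and Suslin \cite{Su}. Fasel, Rao and Swan \cite{FRS} proved the same in rank $d-1$ when $(d-1)!$ is invertible. See \cite{AF} for a survey and \cite{BFL} for recent work over the reals. In the opposite direction, there are the examples of \cite{MK}, which were reinterpreted in \cite{We}:

\begin{theorem*}[Mohan Kumar]
For every prime $p$ and every algebraically closed field, there is a smooth affine variety of dimension $p+2$ with a non-free stably free module of rank $p$.
\end{theorem*}

We remove the assumption that the rank is prime.

\begin{theoremB}
For every $r\geq 2$ and every field $k$, there is a smooth rational affine $k$-variety of dimension $r+2$ with a non-free stably free module of rank $r$. If $k$ has a simple extension whose degree is not coprime to $r!$, there is such a variety of dimension $r+1$.
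\end{theoremB}

Thus, the bound of Fasel, Rao and Swan is optimal in every dimension $d\geq 4$ (Corollary~\ref{cor:range}).

\medskip

One step of our argument resembles the computation of the Chow-Witt rings of split quadrics by Hornbostel, Xie and Zibrowius \cite[\S\S\,5--6]{HXZ}. They use two disjoint linear subspaces of the quadric. Pushforward from one and restriction to the other form a split exact sequence, and products of pushed-forward classes vanish when one subspace can be moved onto the other. We use an analogous sequence for the split conic $\PP^1$, with $\K_0$ in place of their cohomology theories, over a base $Y$ that may be singular. Homotopy invariance fails for such $Y$, but the split sequence survives. The vanishing of products then turns the Euler class of certain bundles on $Y\times\PP^1$ into an additive operation $\Theta_r$ on $\K_0(Y)$. If one of our rows is completable, the class of a point of $Y$ must lie in the image of $\Theta_r$ (Section~\ref{sec:euler}). To exclude this for a cone, we construct a homomorphism from $\K_0(Y)$ to a vector space of characteristic $p$ that detects the point and converts $\Theta_r$ into multiplication by $\pm r!$ (Sections~\ref{sec:atiyah} and~\ref{sec:cones}).

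Several ideas have earlier sources. Patching a bundle from a hypothetical completion is the technique of \cite{MK}. The factorial is that of Bott's integrality theorem, which was applied to unimodular rows by Swan and Towber \cite{ST} and made algebraic by Mohan Kumar and Nori \cite[\S\,17]{Sw}. Our homomorphism is a $\K$-theoretic form of Mumford's differential invariant of zero-cycles \cite{Mu}, built from traces of Atiyah classes as in \cite{BF}. That cones can have non-trivial $\K_0$ is well known; see \cite{Sr}. The passage from graded rings to polynomial rings is the homotopy trick of Swan and Weibel.

\section{Conventions and notation}

\subsection{Commutative algebra}
All rings are commutative.
\begin{itemize}
\item A row $v\in A^{r+1}$ is \textbf{unimodular} if its entries generate the unit ideal. In that case, $P(v)$ denotes the kernel of $v\colon A^{r+1}\to A$. It is stably free of rank $r$.
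\item A row is \textbf{completable} if it is the first row of an invertible matrix. A unimodular row $v$ is completable if and only if $P(v)$ is free. Ring homomorphisms preserve completability.
\end{itemize}

\subsection{Algebraic geometry}
A variety is an integral quasi-projective scheme over a field $k$. We fix an integer $r\geq 2$.
\begin{itemize}
\item $\K_0(Z)$ is the Grothendieck ring of vector bundles on a variety $Z$. A coherent sheaf $\Ff$ of finite Tor-dimension has a finite resolution by vector bundles, and hence a class $[\Ff]\in\K_0(Z)$. For the $\lambda$-ring structure, the projective bundle theorem and the splitting principle, see \cite{FL}. None of these requires $Z$ to be regular.
\item $\psi^j$ denotes the $j$-th Adams operation, and
\[
\Theta_r:=\sum_{j=0}^r(-1)^j\binom{r}{j}\psi^{j+1}.
\]
This operation is additive and commutes with pullbacks. For a line bundle $L$, it satisfies
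\begin{equation}\label{eq:theta}
\Theta_r[L]=[L]\,(1-[L])^r.
\end{equation}
\item The \textbf{Euler class} of a vector bundle $E$ is $e(E):=\sum_i(-1)^i[\Lambda^iE^\vee]$. If $E$ has a regular section with zero scheme $W$, then the Koszul resolution gives $e(E)=[\Oo_W]$.
\end{itemize}

\section{Euler classes over the split conic}\label{sec:euler}

\subsection{The split exact sequence}
Let $Y$ be a variety. We view $\K_0(Y\times\PP^1)$ as a $\K_0(Y)$-algebra, write $\iota_\infty$ for the inclusion of $Y\times\infty$, and put
\[
\beta:=[\Oo_{Y\times 0}]=1-[\Oo(-1)].
\]

\begin{lemma}\label{lem:split}
We have $\beta^2=0$, and the following sequence is split exact:
\[
0\longrightarrow\K_0(Y)\xrightarrow{\;\cdot\beta\;}\K_0(Y\times\PP^1)\xrightarrow{\;\iota_\infty^*\;}\K_0(Y)\longrightarrow 0.
\]
\end{lemma}
\begin{proof}
The class $\beta$ is represented by each of the disjoint divisors $Y\times 0$ and $Y\times\infty$. Hence $\beta^2=0$ and $\iota_\infty^*\beta=0$. By the projective bundle theorem, $1$ and $\beta$ form a basis over $\K_0(Y)$.
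\end{proof}

\begin{proposition}\label{prop:euler}
Let $E$ be a vector bundle of rank $r+1$ on $Y\times\PP^1$ that is trivial on $Y\times\infty$. Then $e(E)=\Theta_r(\xi)\,\beta$ for some $\xi\in\K_0(Y)$.
\end{proposition}
\begin{proof}
We use the $\gamma$-operations $\gamma_t=\lambda_{t/(1-t)}$, and first show that
\begin{equation}\label{eq:gamma}
\gamma^{r+1}(\xi\beta)=\Theta_r(\xi)\,\beta\qquad\text{for all }\xi\in\K_0(Y).
\end{equation}
For $i\geq 1$, the class $\gamma^i(\xi\beta)$ restricts to zero on $Y\times\infty$, so it is a multiple of $\beta$. Since $\beta^2=0$ and $\gamma_t$ takes sums to products, the left side of \eqref{eq:gamma} is additive in $\xi$. By the splitting principle, we may thus assume that $\xi$ is the class $L$ of a line bundle. Then $L\beta$ is the difference of the line bundle classes $L$ and $L-L\beta$, so
\[
\gamma_t(L\beta)=\frac{1+t(L-1)}{1+t(L-1)-tL\beta}=1+\frac{tL\beta}{1+t(L-1)}.
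\]
The coefficient of $t^{r+1}$ is $L(1-L)^r\beta$. This proves \eqref{eq:gamma}.

By Lemma~\ref{lem:split}, $[E^\vee]-(r+1)=\xi'\beta$ for some $\xi'\in\K_0(Y)$. Moreover,
\[
\gamma_t\big([E^\vee]-(r+1)\big)=\sum_{i=0}^{r+1}[\Lambda^iE^\vee]\,t^i(1-t)^{r+1-i}.
\]
Comparing coefficients of $t^{r+1}$ gives $\Theta_r(\xi')\beta=(-1)^{r+1}e(E)$. So we can take $\xi=(-1)^{r+1}\xi'$.
\end{proof}

\subsection{Unimodular rows}
For the rest of this section, $Y=\Spec A$ is an affine variety of dimension $r$ over $k$, and $o\in Y(k)$ is a smooth point. We write $y$ for the coordinate on $\AA^1\subset\PP^1$.

\begin{definition}
A row $v\in A[y]^{r+1}$ is \emph{centred at $o$} if there is an open neighbourhood $U\subset\AA^1$ of $0$ such that the zero scheme of $v$ in $Y\times U$ is the reduced point $(o,0)$.
\end{definition}

Such a row is unimodular over $A\otimes_kk(y)$.

\begin{theorem}\label{thm:obstruction}
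If $v$ is centred at $o$ and completable over $A\otimes_kk(y)$, then $[\Oo_o]$ lies in the image of $\Theta_r\colon\K_0(Y)\to\K_0(Y)$.
\end{theorem}
\begin{proof}
A completion of $v$ and its inverse have a common denominator in $k[y]$. After replacing $U$ by a smaller neighbourhood of $0$, we thus have an invertible matrix $g$ over $Y\times(U-0)$ with first row $v$. Use $g$ to glue the trivial bundles of rank $r+1$ on $Y\times U$ and on $Y\times(\PP^1-0)$. We obtain a bundle $E$ on $Y\times\PP^1$ with a section that equals $v$ in the first chart and $(1,0,\dots,0)$ in the second.

The zero scheme of this section is the reduced point $(o,0)$. The section is regular, because the $r+1$ entries of $v$ generate the maximal ideal of a regular local ring of dimension $r+1$. Hence $e(E)=[\Oo_{(o,0)}]=[\Oo_o]\,\beta$. On the other hand, $E$ is trivial on $Y\times\infty$, so $e(E)=\Theta_r(\xi)\beta$ by Proposition~\ref{prop:euler}. Multiplication by $\beta$ is injective on $\K_0(Y)$, so $[\Oo_o]=\Theta_r(\xi)$.
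\end{proof}

We will apply this through a compactification.

\begin{corollary}\label{cor:criterion}
Let $Y$ be open in a projective variety $Z$, with reduced complement $\partial Y$, and assume that $Z$ is regular at all points of $\partial Y$. Suppose that there is a homomorphism $\rho$ from $\K_0(Z)$ to some abelian group such that
\begin{enumerate}
\item $\rho[\Ff]=0$ for every coherent $\Oo_{\partial Y}$-module $\Ff$,
\item $\rho\circ\Theta_r=0$, and
\item $\rho[\Oo_o]\neq 0$.
\end{enumerate}
Then no row centred at $o$ is completable over $A\otimes_kk(y)$.
\end{corollary}
\begin{proof}
Any vector bundle on $Y$ extends to a coherent sheaf on $Z$, and this sheaf has finite Tor-dimension by the regularity assumption. So $\K_0(Z)\to\K_0(Y)$ is surjective. By the localization theorem \cite[Theorem~7.4]{TT}, its kernel is generated by perfect complexes that are acyclic on $Y$. The cohomology sheaves of such a complex have finite filtrations whose quotients are coherent $\Oo_{\partial Y}$-modules, and all these sheaves have finite Tor-dimension. By (1), $\rho$ therefore factors through $\K_0(Y)$. By (2) and surjectivity, the induced map vanishes on $\Theta_r(\K_0(Y))$. Now use (3) and Theorem~\ref{thm:obstruction}.
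\end{proof}

\section{Traces of Atiyah classes}\label{sec:atiyah}

In this section, $Z$ is a projective variety of dimension $r$ over $k$. A \emph{derivation} is an additive map $D\colon\Oo_Z\to\Oo_Z$ that satisfies the Leibniz rule. It need not be $k$-linear. For Atiyah classes and for the trace $\tr\colon\Ext^i(\Ff,\Ff)\to\H^i(Z,\Oo_Z)$ of a perfect complex $\Ff$, we refer to \cite[\S\,10.1]{HL} and \cite{BF}.

\subsection{Additive structure}
Given a derivation $D$ and an $\Oo_Z$-module $\Ff$, let $J_D\Ff$ be the sheaf $\Ff\oplus\Ff$ with the module structure
\[
f\cdot(u,u')=(fu,\;fu'+D(f)u).
\]
The functor $J_D$ is exact, and there is a natural extension
\begin{equation}\label{eq:jets}
0\longrightarrow\Ff\longrightarrow J_D\Ff\longrightarrow\Ff\longrightarrow 0.
\end{equation}
We denote its class by $\at_D(\Ff)\in\Ext^1(\Ff,\Ff)$. Applied termwise, the construction also defines $\at_D$ for complexes, compatibly with quasi-isomorphisms.

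A splitting of \eqref{eq:jets} is the same as a \emph{$D$-connection}, that is, an additive map $\nabla\colon\Ff\to\Ff$ with $\nabla(fu)=f\nabla u+D(f)u$. A vector bundle $V$ has $D$-connections $\nabla_\alpha$ on the members of an affine open cover, and $\at_D(V)\in\H^1(Z,\sEnd V)$ is represented by the \v{C}ech cocycle $(\nabla_{\alpha'}-\nabla_\alpha)$.

\begin{lemma}\label{lem:atiyah}
Let $\Ff$ be an $\Oo_Z$-module, and let $D$ and $D'$ be derivations.
\begin{enumerate}
\item $\at_D(\Ff)\at_{D'}(\Ff)=-\at_{D'}(\Ff)\at_D(\Ff)$ in $\Ext^2(\Ff,\Ff)$.
\item If $\Ff$ is annihilated by the image of $D$, then $\at_D(\Ff)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Form the sequence \eqref{eq:jets} for each term of $0\to\Ff\to J_{D'}\Ff\to\Ff\to 0$. The result is a commutative $3\times 3$ diagram with exact rows and columns. Its outer rows represent $\at_{D'}(\Ff)$, and its outer columns represent $\at_D(\Ff)$. The two Yoneda composites along the border of such a diagram are negatives of each other \cite[Chapter~VIII, Lemma~3.1]{ML}. This proves (1). In (2), the zero map is a $D$-connection.
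\end{proof}

Now fix $r$ derivations $D_0,\dots,D_{r-1}$. For a perfect complex $\Ff$, put
\[
\tau(\Ff):=\tr\big(\at_{D_0}(\Ff)\cdots\at_{D_{r-1}}(\Ff)\big)\in\H^r(Z,\Oo_Z).
\]
This depends only on the isomorphism class of $\Ff$ in the derived category.

\begin{lemma}\label{lem:additive}
There is a homomorphism $\tau\colon\K_0(Z)\to\H^r(Z,\Oo_Z)$ that sends $[\Ff]$ to $\tau(\Ff)$ for every coherent sheaf $\Ff$ of finite Tor-dimension.
\end{lemma}
\begin{proof}
Let $V^\bullet$ be a bounded complex of vector bundles with differential $d$, and choose local $D_j$-connections $\nabla_\alpha$ on all its terms. In the total \v{C}ech complex of $\sHom^\bullet(V^\bullet,V^\bullet)$, the class $\at_{D_j}(V^\bullet)$ is represented by the sum of two cochains. One is the $1$-cochain $(\nabla_{\alpha'}-\nabla_\alpha)$, which consists of endomorphisms of degree zero. The other is the $0$-cochain $\pm(d\nabla_\alpha-\nabla_\alpha d)$, which consists of endomorphisms of degree one. The trace vanishes on endomorphisms of positive degree, so only the product of the $1$-cochains contributes to $\tau$. Therefore
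\[
\tau(V^\bullet)=\sum_i(-1)^i\tau(V^i).
\]
Applied to short exact sequences of bundles, which are acyclic complexes, this formula shows that $\tau$ is defined on $\K_0(Z)$. Applied to a resolution of $\Ff$, it gives the remaining claim.
\end{proof}

\subsection{Multiplicative structure}
The homomorphism $\tau$ behaves like the component of degree $r$ of a Chern character, although no denominators occur in its definition.

\begin{proposition}\label{prop:factorial}
We have $\tau\circ\Theta_r=(-1)^r\,r!\,\tau$.
\end{proposition}
\begin{proof}
Let $V$ be a vector bundle of rank $n$. Express the symmetric polynomial $\sum_{i=1}^nz_i(1-z_i)^r$ in terms of elementary symmetric polynomials. This yields integers $c_\pi$, indexed by finitely many tensor products $\pi$ of exterior powers of the standard representation of $\GL_n$, such that
\begin{equation}\label{eq:character}
\Theta_r[V]=\sum_\pi c_\pi[V^\pi]\qquad\text{and}\qquad\sum_\pi c_\pi\tr\pi(g)=\tr\big(g(1-g)^r\big).
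\end{equation}
Here, $V^\pi$ is the corresponding tensor product of exterior powers of $V$. The first identity follows from \eqref{eq:theta} and the splitting principle. The second holds for diagonalizable complex matrices $g$. It is thus an identity of integral polynomials, and holds over every ring.

Let $X_0,\dots,X_{r-1}$ be $n\times n$ matrices over a ring $B$, and consider
\[
g=(1+\epsilon_0X_0)\cdots(1+\epsilon_{r-1}X_{r-1})
\]
over $B[\epsilon_0,\dots,\epsilon_{r-1}]/(\epsilon_0^2,\dots,\epsilon_{r-1}^2)$. Then $\pi(g)$ is the ordered product of the factors $1+\epsilon_i\,d\pi(X_i)$, where $d\pi$ is the differential of $\pi$. Also,
\[
g(g-1)^r=\epsilon_0\cdots\epsilon_{r-1}\sum_\sigma X_{\sigma(0)}\cdots X_{\sigma(r-1)},
\]
where $\sigma$ runs over the permutations of $\{0,\dots,r-1\}$. The coefficient of $\epsilon_0\cdots\epsilon_{r-1}$ in the second identity of \eqref{eq:character} therefore reads
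\begin{equation}\label{eq:multilinear}
\sum_\pi c_\pi\tr\big(d\pi(X_0)\cdots d\pi(X_{r-1})\big)=(-1)^r\sum_\sigma\tr\big(X_{\sigma(0)}\cdots X_{\sigma(r-1)}\big).
\end{equation}
We view this as an equality of $\Oo_Z$-linear maps $(\sEnd V)^{\otimes r}\to\Oo_Z$, and evaluate both sides on the cup product
\[
\at_{D_0}(V)\cup\dots\cup\at_{D_{r-1}}(V)\in\H^r\big(Z,(\sEnd V)^{\otimes r}\big).
\]

A local $D$-connection on $V$ induces one on $V^\pi$ by the Leibniz rule, so $\at_D(V^\pi)=d\pi(\at_D(V))$. Hence the left side of \eqref{eq:multilinear} gives $\sum_\pi c_\pi\tau(V^\pi)=\tau(\Theta_r[V])$.

On the right side, the cup product is graded commutative with respect to permutations of the tensor factors. The summand indexed by $\sigma$ thus gives
\[
\sgn(\sigma)\,\tr\big(\at_{D_{\sigma(0)}}(V)\cdots\at_{D_{\sigma(r-1)}}(V)\big).
\]
By Lemma~\ref{lem:atiyah}(1), this equals $\tau(V)$. There are $r!$ summands, so $\tau(\Theta_r[V])=(-1)^rr!\,\tau(V)$.
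\end{proof}

\subsection{The class of a point}
Let $o\in Z(k)$ be a smooth point, with maximal ideal $\mm_o$. A derivation $D$ defines a $k$-linear form
\[
D(o)\colon\mm_o/\mm_o^2\longrightarrow k,\qquad f\longmapsto(Df)(o),
\]
even if $D$ itself is not $k$-linear.

\begin{proposition}\label{prop:point}
Suppose that $Z$ is a hypersurface of degree $m\geq r+2$ in $\PP^{r+1}$, and that the forms $D_0(o),\dots,D_{r-1}(o)$ are linearly independent. Then $\tau(\Oo_o)\neq 0$.
\end{proposition}
\begin{proof}
As $o$ is a smooth point, the Yoneda algebra $\Ext^\bullet(\Oo_o,\Oo_o)$ is the exterior algebra on $\Ext^1(\Oo_o,\Oo_o)=\Hom_k(\mm_o/\mm_o^2,k)$. An element $f\in\mm_o$ acts on $J_D\Oo_o$ by $(u,u')\mapsto(0,(Df)(o)u)$, so $\at_D(\Oo_o)$ corresponds to $\pm D(o)$. Hence
\[
c:=\at_{D_0}(\Oo_o)\cdots\at_{D_{r-1}}(\Oo_o)
\]
is a non-zero element of the one-dimensional space $\Ext^r(\Oo_o,\Oo_o)$.

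The dualizing sheaf of $Z$ is $\omega=\Oo_Z(m-r-2)$. Since $m\geq r+2$, it has a global section $w$ with $w(o)\neq 0$. Multiplication by $w$ generates $\Hom(\Oo_o,\Oo_o\otimes\omega)$. By Serre duality for the self-dual perfect complex $R\sHom(\Oo_o,\Oo_o)$, the pairing
\[
\Hom(\Oo_o,\Oo_o\otimes\omega)\times\Ext^r(\Oo_o,\Oo_o)\longrightarrow\H^r(Z,\omega)\cong k,\qquad(\phi,c')\longmapsto\tr(\phi\circ c'),
\]
is perfect. So $w\cdot\tr(c)\neq 0$, and in particular $\tau(\Oo_o)=\tr(c)\neq 0$.
\end{proof}

\section{Fermat cones and the Hermite ring conjecture}\label{sec:cones}

We keep the notation and the assumptions of Theorem~A, and put
\[
F(x):=x_0^m+\dots+x_r^m,\qquad S:=K[x_0,\dots,x_r]/(F).
\]
As $p\nmid m$, the hypersurface $\Spec S$ is smooth away from the origin. Since $r\geq 2$, it is normal and geometrically integral. The row
\[
v(t):=(a_0-tx_0,\dots,a_r-tx_r)
\]
is unimodular over $S[t]$. Indeed, its entries generate an ideal that contains $F(a)-F(tx)=F(a)$, and $F(a)$ is a unit in $K$.

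\subsection{The graded ring}

\begin{theorem}\label{thm:graded}
The row $v(1)=(a_0-x_0,\dots,a_r-x_r)$ is not completable over $S$.
\end{theorem}
\begin{proof}
Let $k$ be a field obtained from $k_0(a_0,\dots,a_{r-1})$ by adjoining an element $b$ with
\[
b^m=-(a_0^m+\dots+a_{r-1}^m).
\]
This extension is finite and separable, and $b\neq 0$. Put $A:=k[x_0,\dots,x_r]/(F)$ and $Y:=\Spec A$. Then $o:=(a_0,\dots,a_{r-1},b)$ is a smooth $k$-point of $Y$, with local parameters $x_j-a_j$ for $0\leq j\leq r-1$.

Embed $K$ into $k(y)$ by sending $a_r$ to $b+y$. The induced homomorphism $S\to A\otimes_kk(y)$ takes $v(1)$ to
\[
v:=(a_0-x_0,\;\dots,\;a_{r-1}-x_{r-1},\;b+y-x_r).
\]
The zero scheme of $v$ in $Y\times\AA^1$ maps isomorphically onto $\Spec k[y]/((b+y)^m-b^m)$, and $y=0$ is a simple root of this polynomial. So $v$ is centred at $o$. It suffices to verify the hypotheses of Corollary~\ref{cor:criterion}.

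Let $Z\subset\PP^{r+1}_k$ be the projective closure of $Y$. It is the cone over the smooth Fermat hypersurface $\partial Y$, and it is smooth away from the vertex, which lies in $Y$. We define $r$ derivations on $Z$ as follows.
\begin{itemize}
\item $D_0$ is the $k$-linear Euler derivation, given on $A$ by $D_0(x_j)=x_j$. It is well defined because $F$ is homogeneous. The affine charts of $Z$ that cover $\partial Y$ have coordinates $x_i/x_j$ and $1/x_j$, and
\[
D_0(x_i/x_j)=0,\qquad D_0(1/x_j)=-1/x_j.
\]
So $D_0$ extends to $Z$, and its image is contained in the ideal sheaf of $\partial Y$.
\item For $1\leq i\leq r-1$, the derivation $\partial/\partial a_i$ of $k_0(a_0,\dots,a_{r-1})$ extends to the separable extension $k$. As $Z$ is defined over $k_0$, we obtain a derivation $D_i$ on $Z$ that acts on the coefficients and kills all $x_j$.
\end{itemize}
Let $\rho:=\tau\colon\K_0(Z)\to\H^r(Z,\Oo_Z)$ be the associated homomorphism of Lemma~\ref{lem:additive}.

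If $\Ff$ is a coherent $\Oo_{\partial Y}$-module, then $\at_{D_0}(\Ff)=0$ by Lemma~\ref{lem:atiyah}(2). This gives condition (1). The group $\H^r(Z,\Oo_Z)$ is killed by $p$, and $p$ divides $r!$, so condition (2) follows from Proposition~\ref{prop:factorial}. Finally, for $0\leq j\leq r-1$ and $1\leq i\leq r-1$, we have
\[
\big(D_0(x_j-a_j)\big)(o)=a_j,\qquad\big(D_i(x_j-a_j)\big)(o)=-\delta_{ij}.
\]
The resulting $r\times r$ matrix has determinant $\pm a_0\neq 0$. So condition (3) holds by Proposition~\ref{prop:point}.
\end{proof}

\subsection{The local ring}
We use Quillen's patching theorem \cite[Theorem~1]{Qu}: a finitely presented $S[t]$-module is extended from $S$ if its localization at each maximal ideal $\mm$ of $S$ is extended from $S_\mm$.

\begin{proof}[Proof of Theorem~A]
Let $\mm$ be a maximal ideal of $S$ other than the origin, and choose $j$ with $x_j\notin\mm$. Then $S_\mm[t]/(a_j-tx_j)\cong S_\mm$ is a local ring, so one of the other entries of $v(t)$ is a unit modulo $a_j-tx_j$. Thus, two entries of $v(t)$ generate the unit ideal of $S_\mm[t]$. Elementary operations turn a third entry into $1$, and so $v(t)$ is completable over $S_\mm[t]$.

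Suppose that $v(t)$ were also completable over $R[t]$. Then $P(v(t))$ would become free after localization at every maximal ideal of $S$, and hence would be extended from $S$. Setting $t=1$ and $t=0$, we would get $P(v(1))\cong P(v(0))$. The second module is free, since the entries of $v(0)$ are units. This contradicts Theorem~\ref{thm:graded}.
\end{proof}

\begin{corollary}\label{cor:variants}
Let $p$ be a prime and $r\geq p$. There is a noetherian local domain $R'$ with a non-free stably free $R'[t]$-module of rank $r$, of each of the following kinds:
\begin{enumerate}
\item $R'$ has characteristic zero, residue characteristic $p$ and dimension $r+1$;
\item $R'$ is the local ring of a rational point on a variety over any given field $k_0$ of characteristic $p$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (1), localize $\ZZ[a_0,\dots,a_r,x_0,\dots,x_r]/(F(x))$ at the prime ideal $(p,x_0,\dots,x_r)$, and take $k_0=\FF_p$ in Theorem~A. For (2), localize $k_0[a_0,\dots,a_r,x_0,\dots,x_r]/(F(x))$ at the point $a=(1,0,\dots,0)$, $x=0$. In both cases $F(a)$ is a unit, so $v(t)$ is unimodular over $R'[t]$. The canonical homomorphism $R'\to R$ shows that it is not completable.
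\end{proof}

Together with the results of Plumstead and Rao quoted in the introduction, Theorem~A gives:

\begin{corollary}
Let $p$ be a prime and $r\geq 2$. The following are equivalent:
\begin{enumerate}
\item For every noetherian local $\FF_p$-algebra $R$ of dimension $r$, all stably free $R[t]$-modules of rank $r$ are free.
\item $p>r$.\qed
\end{enumerate}
\end{corollary}

\section{Smooth affine varieties}\label{sec:smooth}

Let $k$ be a field, and let $c\in\PP^1_k$ be a closed point whose degree $n$ is divisible by a prime $\ell\leq r$. The curve $C:=\PP^1-c$ is affine. Put $Y:=C^r=\Spec A$, and choose a point $o\in Y(k)$.

Choose $u_1,\dots,u_r\in\mm_o$ that generate $\mm_o/\mm_o^2$. Then $o$ is a reduced isolated point of their zero scheme. So there is an element $s\in A$ whose image in $A/(u_1,\dots,u_r)$ is the idempotent with support $o$. The zero scheme in $Y\times\AA^1$ of the row
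\[
v:=(u_1,\;\dots,\;u_r,\;1-s+sy)
\]
is the reduced point $(o,0)$. Hence $v$ is centred at $o$, and it is unimodular over $A[y^{\pm1}]$.

\begin{proposition}\label{prop:curves}
The row $v$ is not completable over $A\otimes_kk(y)$.
\end{proposition}
\begin{proof}
We apply Corollary~\ref{cor:criterion} to $Z:=(\PP^1)^r$. By Lemma~\ref{lem:split} and induction,
\[
\K_0(Z)=\ZZ[\beta_1,\dots,\beta_r]/(\beta_1^2,\dots,\beta_r^2),
\]
where $\beta_i$ is pulled back from the $i$-th factor. Let $\rho\colon\K_0(Z)\to\ZZ/\ell$ be the coefficient of $\beta_1\cdots\beta_r$, reduced modulo $\ell$. Then $\rho[\Oo_o]=1$, which is condition (3).

The boundary $\partial Y$ is the union of the preimages $H_i$ of $c$ under the $r$ projections. So any coherent $\Oo_{\partial Y}$-module has a finite filtration by coherent sheaves on the $H_i$. Each $H_i$ is a product of projective lines over the residue field of $c$. Hence its Grothendieck group of coherent sheaves is generated by restrictions of line bundles on $Z$. The class of such a sheaf in $\K_0(Z)$ is therefore a multiple of
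\[
[\Oo_{H_i}]=1-(1-\beta_i)^n=n\beta_i.
\]
This gives condition (1).

The group $\K_0(Z)$ is generated by the classes $L=\prod_i(1-m_i\beta_i)$ of line bundles, where $m_i\in\ZZ$. By \eqref{eq:theta},
\[
\Theta_r(L)=L(1-L)^r=r!\,m_1\cdots m_r\,\beta_1\cdots\beta_r.
\]
As $\ell$ divides $r!$, condition (2) follows.
\end{proof}

\begin{proof}[Proof of Theorem~B]
A simple extension of $k$ whose degree is not coprime to $r!$ defines a closed point $c$ as above. By Proposition~\ref{prop:curves}, $P(v)$ is then a non-free stably free module of rank $r$ on the smooth rational affine variety $C^r\times\Gm$, which has dimension $r+1$.

For arbitrary $k$, let $\mathcal{C}\subset\AA^1\times\PP^1$ be the complement of the curve $T_0^2=wT_1^2$, where $w$ is the coordinate on $\AA^1$. This surface is affine, and smooth over $\AA^1$. Its generic fibre $C$ is the complement of a closed point of degree two in $\PP^1_{k(w)}$. Let $\mathcal{Y}$ be the $r$-fold fibre power of $\mathcal{C}$ over $\AA^1$. The row $v$ on $C^r\times\Gm$ extends to a unimodular row on $\mathcal{Y}|_W\times\Gm$ for some non-empty open $W\subset\AA^1$. This is a smooth rational affine $k$-variety of dimension $r+2$. The extended row is not completable, because its restriction to the generic fibre is not.
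\end{proof}

\begin{remark}
If $k$ has characteristic different from two, we can take for $C$ the affine conic $X^2-wU^2=1$ over $k(w)$. The example then becomes the row
\[
\Big(U_1,\;\dots,\;U_r,\;1+(y-1)\prod_{i=1}^r\frac{1+X_i}{2}\Big)
\]
over the ring $k[w^{\pm1},y^{\pm1},X_1,U_1,\dots,X_r,U_r]/(X_i^2-wU_i^2-1:1\leq i\leq r)$.
\end{remark}

\begin{corollary}\label{cor:range}
Let $k$ be an algebraically closed field in which $(d-1)!$ is invertible. There is a smooth affine $k$-variety of dimension $d$ with a non-free stably free module of rank $r$ if and only if $2\leq r\leq d-2$.
\end{corollary}
\begin{proof}
For $2\leq r\leq d-2$, take the product of the variety of Theorem~B with an affine space. Stably free modules of rank one are free over any ring. Those of rank at least $d-1$ are free by the theorems of Bass, Suslin and Fasel--Rao--Swan quoted in the introduction.
\end{proof}

\end{document}
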